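# On simple modules at the critical level over affine Lie superalgebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the characters of all simple highest weight modules at the critical level over the affinization of $\mathfrak{gl}(m|n)$. The numerator of the formula is a limit of global basis elements in tensor products of level zero fundamental representations of quantum affine $\mathfrak{sl}_{m+n}$. The denominator is an explicit product. We deduce this from a formula valid for the non-twisted affinization of every simple finite-dimensional Kac–Moody superalgebra.

## 1. Introduction

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n$ be $\mathfrak{gl}(m|n)$ or a simple finite-dimensional Kac–Moody superalgebra, and let $\hat{\mathfrak g}$ be its non-twisted affinization. At the critical level the central extension is given by $-\frac12$ times the Killing form. For $x\in\mathfrak h^*$ let $L(x)$ be the simple module at this level with highest weight $x-\rho$. Put $q=e^{-\delta}$ and
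$$\mathsf K(x)=e^{x-\rho}\prod_{\alpha\in\hat\Delta^+_{re,\bar0}}(1-e^{-\alpha})^{-1}\prod_{\alpha\in\hat\Delta^+_{re,\bar1}}(1+e^{-\alpha}).$$
M. Gorelik [G] proved the Kac–Kazhdan formula $\operatorname{ch}L(x)=\mathsf K(x)$ when no real root factor of the Shapovalov determinants vanishes at $x$. This hypothesis excludes every atypical weight. In this paper we find $\operatorname{ch}L(x)$ for all $x$.

For Lie algebras the generic formula was conjectured in [KK], and its proofs are surveyed in [G]. Dominant integral weights were treated by T. Arakawa [Ar] and by E. Frenkel and D. Gaitsgory [FG]. Regular weights are the subject of the Feigin–Frenkel conjecture. T. Arakawa and P. Fiebig [AF] proved its subgeneric case, and a proof has been announced by G. Dhillon and D. Yang.

For superalgebras, V. Kac and M. Wakimoto [KW, 9.1] singled out the critical level as a case outside their conjectural formula; see [GK] for results on that formula. The centre at this level is studied in [MR], [AFN]. The finite-dimensional analogue of our main theorem is J. Brundan's conjecture [Br], proven in [CLW] and [BLW].

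### 1.1. Main result

Let $\mathfrak g=\mathfrak{gl}(m|n)$ and $r=m+n\ge2$. The positive roots are $\varepsilon_i-\varepsilon_j$, $i<j$. The signs $\sigma_j=(\varepsilon_j,\varepsilon_j)$, of which $n$ are negative, may come in any order. Put $x_j=(x,\varepsilon_j)$ and assume first that all $x_j$ are integers. Set
$$\tau_a=\sum_{j:\,x_j=a}\sigma_j\quad(a\in\mathbb Z),\qquad d=\tfrac12\Big(r-\sum_a|\tau_a|\Big).$$
Thus $d$ is the atypicality of $x$. Let $X_\tau$ be the set of integral weights with the same $\tau$.

Let $\mathbf U$ be the quantum loop algebra of $\mathfrak{sl}_r$, with the conventions of [L] and the parameter $-v^{-1}$. Let $\Lambda_a$ be its fundamental module over $\mathbb Q(v)((q))$ whose basis consists of the subsets of $\{1,\dots,r\}$ of size $n+\tau_a$. The generator $F_i$ replaces $i$ by $i+1$ modulo $r$, or gives zero if this is impossible. In addition $F_r$ multiplies by $q^a$. The generator $E_i$ reverses the action of $F_i$. For a finite interval $I\subset\mathbb Z$ containing all $x_j$, put
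$$\mathbb M_I=\bigotimes_{a\in I}\Lambda_a,\qquad M_x=\bigotimes_{a\in I}S_a(x),$$
with the factors in decreasing order of $a$, where
$$S_a(x)=\{j:\sigma_j=1,\ x_j=a\}\cup\{j:\sigma_j=-1,\ x_j\ne a\}.$$

Let $\psi$ be the bar involution of $\mathbb M_I$ given by the quasi-$R$-matrix, normalized to fix $\bigotimes_a\{1,\dots,n+\tau_a\}$. It inverts $v$ and commutes with $q,E_i,F_i$. M. Kashiwara's global basis [Kas, §8] gives unique $\psi$-invariant vectors
$$b_x=\sum_y\ell^I_{xy}(v,q)M_y,\qquad \ell^I_{xy}\in\delta_{xy}+v\mathbb Z[v][[q]].$$
Write $(z;q)=\prod_{i\ge0}(1-zq^i)$.

**1.1.1. Theorem.** *As $I$ increases to $\mathbb Z$, each coefficient of $\ell^I_{xy}$ stabilizes. If $\ell_{xy}$ denotes the limit, then*
$$\operatorname{ch}L(x)=\frac{\sum_{y\in X_\tau}\ell_{xy}(1,q)\,\mathsf K(y)}{(q;q)^{2d}\displaystyle\prod_{a>b,\ \tau_a\tau_b>0}(1-q^{a-b})^{\min(|\tau_a|,|\tau_b|)}}.$$
*For arbitrary $x$, partition the indices by the class of $x_j$ modulo $\mathbb Z$ and translate each class into $\mathbb Z$. The formula then holds with $\ell_{xy}$ and the denominator replaced by their products over the parts. A part with one element contributes $1$.*

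For $n=0$ and $x$ regular dominant integral, $b_x=\sum_w(-v)^{l(w)}M_{wx}$, and we recover the formula of [Ar], [FG].

### 1.2. Other types

Let $\mathfrak g$ be simple, and let $X\subset\mathfrak h^*$ be a coset of the root lattice. In Section 2 we define three $X\times X$ matrices $J,\mathsf R,h$ over $\mathbb Z[v^{\pm1}][[q]]$ in terms of the root system. They lie in a group $\mathcal G$ of unitriangular matrices. Let $\mathcal G_+$ consist of the $P\in\mathcal G$ such that $P-1$ has entries in $v\mathbb Z[v][[q]]$. A bar denotes the substitution $v\mapsto v^{-1}$.

**1.2.1. Theorem.** *There is a unique $W\in\mathcal G$ with $\overline W=\mathsf RW$ and $J^{-1}hW\in\mathcal G_+$. Its coefficients are non-negative, and*
$$\mathsf K(x)=\sum_{y\in X}W_{xy}(1,q)\operatorname{ch}L(y)\qquad(x\in X).$$

Twisted affinizations are not treated here.

### 1.3. Outline of the proof

To each direction $\xi$ of deformation of the highest weight we attach a matrix $P^\xi$ of graded multiplicities. Section 3 lists five properties (A)–(E) of these matrices. They are proven in Sections 8 and 9. In Sections 4–6 we show that these properties determine how $P^\xi$ changes across each wall, and we obtain Theorem 1.2.1. In Section 7 we identify the wall-crossing operators for $\mathfrak{gl}(m|n)$ with the braid group action on $\mathbb M_I$.

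Several ideas come from earlier work. The sheaves we use are those of [SV], [BFS], [KV]. Our specialization functor is a relative form of P. Deligne's fibre functor [Kat]. Tracking a graded character across walls is the method of [ALTV]. Replacing an odd index by an exterior power on a finite interval is taken from [BLW]. The formulas of 2.3 and 7.1 were suggested by fixed point formulas for stable envelopes.

## 2. Preliminaries and notation

Except in Section 7, $\mathfrak g$ is simple. We write $\Delta,Q$ for its roots and root lattice, and $\hat\Delta,\hat Q$ for the affine ones. The positive cone is $\hat Q^+$, the height is $\operatorname{ht}$, and the parity is $p$. For $x\in X$ and $\nu\in\hat Q$, the expressions $x-\nu$ and $(x,\nu)$ are computed modulo $\delta$. Put
$$\theta(z)=\sum_{j\in\mathbb Z}q^{j(j-1)/2}z^j=(q;q)(-z;q)(-q/z;q).$$

We use three standard facts about real roots.

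- **(R1)** If $\alpha$ is non-isotropic, $s_\alpha$ permutes the roots and preserves parity. Moreover $\langle\hat Q,\alpha^\vee\rangle$ lies in $\mathbb Z$, and in $2\mathbb Z$ if $\alpha$ is odd.
- **(R2)** If $\alpha$ is isotropic, the roots not orthogonal to $\alpha$ split into pairs $\{\beta,\beta+\alpha\}$.
- **(R3)** The span of mutually orthogonal isotropic roots $\beta_i\in\Delta$ contains no roots other than $\pm\beta_i$.

### 2.1. Matrices

The term with $q^k$ in the entry $(x,y)$ of a matrix $P$ has *degree* $\nu=x-y+k\delta$. We denote its coefficient by $P_{x,\nu}\in\mathbb Z[v^{\pm1}]$. The group $\mathcal G$ consists of the matrices whose degrees lie in $\hat Q^+$ and whose part of degree zero is $1$. Limits are taken coefficientwise. "In bounded height" means modulo the terms whose degree has height above a fixed, arbitrary bound. We write $P(1)$ for the value at $v=1$.

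Let $\mathfrak a$ and $\mathfrak a_1$ be the sets of real linear forms on $\hat Q$ taking the values $0$ and $1$, respectively, on $\delta$. The roots cut $\mathfrak a$ into chambers and $\mathfrak a_1$ into alcoves. Let $C_0$ be the dominant chamber. Fix a generic $\xi_0\in\mathfrak a_1$ which is positive on $\hat\Delta^+$.

### 2.2. The matrix $J$

Let $\gamma$ be a positive real root such that $\gamma/2$ is not a root. Define $Z_\gamma$ by setting $(Z_\gamma)_{x,k\gamma}=1$ in the following two cases, all other coefficients being zero:

- $\gamma$ is isotropic, $(x,\gamma)=0$ and $k=1$;
- $\gamma$ is non-isotropic, $k=\langle x,\gamma^\vee\rangle\in\mathbb Z_{>0}$, and $k$ is odd if $\gamma$ is odd.

For $\xi\in\mathfrak a_1$ put
$$n_\xi(x)=\sum_{\beta\in\hat\Delta^+_{re},\ (x,\beta)=0,\ \xi(\beta)<0}(-1)^{p(\beta)},$$
and regard $v^{n_\xi}$ as a diagonal matrix. For $\xi$ generic on the wall $\xi(\gamma)=0$ set
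$$\Theta_\xi=\Theta(v^{n_\xi}Z_\gamma v^{-n_\xi}),\qquad\text{where }\ \Theta(Z)=(1+v^{-1}Z)(1+vZ)^{-1}.$$
Let $\xi_1,\xi_2,\dots$ be the successive points where a generic ray from $\xi_0$, with direction in $C_0$, meets the walls. Put $J=\cdots\Theta_{\xi_2}\Theta_{\xi_1}$.

### 2.3. Strings and the matrix $\mathsf R$

Let $F\subset\mathfrak a$ be a facet, that is, a face of codimension one. Let $\alpha\in\Delta^+$ vanish on $F$, with $\alpha/2\notin\Delta$. Let $F^\pm$ be the adjacent chamber on which $\pm\alpha>0$.

We partition $X$ into *strings*. If $\alpha$ is isotropic, take the lines $x^k=x-k\alpha$, $k\in\mathbb Z$, with $(x,\alpha)=0$, and put $b=1$. Otherwise take the pairs $x^0,\ x^1=x^0-b\alpha$ with $b=\langle x^0,\alpha^\vee\rangle\in\mathbb Z_{>0}$. Each remaining point is a string by itself.

Put $\rho_F(x)=\sum(-1)^{p(\beta)}\beta$, summed over the $\beta\in\Delta$ which are orthogonal to $x$ and positive on $F$. Let $n_F(x)=\sum(-1)^{p(\beta)}$, summed over those of them which lie in $-\Delta^+$. By (R1) and (R2), $\rho_F(x^{k+1})-\rho_F(x^k)=j_k\alpha$ with $j_k\in\mathbb Z$. Define monomials $u_k$, up to a common factor, and $a_k$ by
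$$u_{k+1}/u_k=q^bv^{j_k},\qquad a_k=v^{n_F(x^k)-n_F(x^{k+1})}.$$
If $\alpha$ is odd non-isotropic and $b$ is even, multiply $a_0$ by $q^{b/2}v^{j_0/2}$.

Define $m_{kl}$ by $m_{kk}=1$ and $m_{k,l+1}=m_{kl}a_lu_l/u_k$. On each string put
$$(B_F^\pm)_{kl}=v^{\pm(l-k)}m_{kl},$$
$$c_F^+(x^k)=\prod_{i>k}\Big(1-v^2\frac{u_i}{u_k}\Big)\prod_{i<k}\Big(1-\frac{u_k}{u_i}\Big),\qquad
c_F^-(x^k)=\prod_{i>k}\Big(1-\frac{u_i}{u_k}\Big)\prod_{i<k}\Big(1-v^2\frac{u_k}{u_i}\Big).$$
Entries of $B_F^\pm$ between different strings are zero. Let $\mathsf R$ be the product of the matrices $B_F^-(B_F^+)^{-1}$ along a generic segment from $C_0$ to $-C_0$, with later factors on the left.

### 2.4. The matrix $h$

Consider families of diagonal matrices $h^C\in\mathcal G$, one for each chamber, such that for every facet $F$
$$h^{F^\pm}(x^k)\,c_F^\pm(x^k)\ \text{ depends only on the string, not on }k\text{ or the sign}.\tag{1}$$
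The strings of all facets generate an equivalence relation on $X$. On each class, (1) determines the family up to one scalar series, which we now fix.

Choose $x$ in the class. Choose a maximal set $\beta_1,\dots,\beta_d\in\Delta^+$ of mutually orthogonal isotropic roots orthogonal to $x$, and let $\Delta'$ be the set of roots orthogonal to all $\beta_i$. Choose $\omega\in\sum\mathbb Z\beta_i$ which is not orthogonal to any root outside $\Delta'$.

Choose an integral $\eta\in\mathfrak a$ which vanishes on the roots $\pm\beta_i$ and on no others, and is positive on every non-isotropic $\alpha\in\Delta'$ with $\langle x,\alpha^\vee\rangle\in\mathbb Z_{>0}$. This is possible by (R3), since the non-isotropic roots of $\Delta'$ form a root system whose span meets $\sum\mathbb R\beta_i$ trivially. Let $C$ be the chamber adjacent to $\eta$ on which all $\beta_i$ are positive. We require
$$(q;q)^d\lim_{t\to\infty}h^C(x+t\omega)\in1+v\mathbb Z[v][[q]].\tag{2}$$
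We show in Section 6 that (1) has solutions and that the limit exists. Take any solution of (1) and (2), for instance the one for which the series (2) equals $1$, and put $h=h^{C_0}$.

## 3. Towards the proof of Theorem 1.2.1

A *direction* is a sign function on $\hat Q^+$ which, on each finite subset, is the sign of an integral linear form. Every real linear form defines a direction. Let $\xi\circ\xi'$ equal $\xi$ where $\xi\ne0$, and $\xi'$ elsewhere. Denote the directions $\pm\operatorname{ht}$ by $\pm$.

Identify an integral form $\xi$ with an element of $\hat{\mathfrak h}^*$ by means of the invariant form. Add $s\xi$, with $s\in\mathbb C$ generic, to the highest weight of $L(x)$. Let $L^\xi(x)$ be the character of the resulting simple module, multiplied by $e^{-s\xi}$.

**3.1. Proposition.** *There are matrices $P^\xi\in\mathcal G$ with the following properties.*

**(A)** *$P^0=1$, $P^+\in\mathcal G_+$ and $P^{-\xi}=\overline{P^\xi}$. The coefficient $P^\xi_{x,\nu}$ depends on $\xi$ only through the signs of $\xi(\mu)$, $0<\mu\le\nu$.*

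**(B)** *$P^{\xi\circ\xi'}(P^\xi)^{-1}$ has non-negative coefficients, and its degrees $\nu$ satisfy $\xi(\nu)=0$.*

**(C)** *For integral $\xi$, $L^\xi(x)=\sum_yP^\xi_{xy}(1)\operatorname{ch}L(y)$.*

**(D)** *Suppose that $\xi(\nu)=0$, and that no $0<\mu<\nu$ satisfies both $\xi(\mu)=0$ and $2(x,\mu)=(\mu,\mu)$. Then $(P^{\xi\circ+}-P^\xi)_{x,\nu}=v^2(P^{\xi\circ-}-P^\xi)_{x,\nu}$.*

**(E)** *The derivative of $(P^-(P^+)^{-1})_{x,k\delta}$ at $v=1$ does not depend on $x$.*

**3.2.** A Laurent polynomial with non-negative integer coefficients and value $0$ or $1$ at $v=1$ is zero or a monomial, respectively. In particular, by (B), $P^{\xi\circ\xi'}(1)=P^\xi(1)$ implies $P^{\xi\circ\xi'}=P^\xi$. In bounded height only finitely many signs change along a segment. Hence $P^\xi$ is constant on any convex set on which $P^\xi(1)$ is constant.

## 4. Generic and subgeneric weights

The first lemma is a form of semi-infinite parabolic induction; compare [F].

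**4.1. Lemma.** *Let $\eta\in\mathfrak a$ be integral and let $\mathfrak l\subset\mathfrak g$ be its centralizer. Then $L^\eta(x)/\mathsf K(x)=\operatorname{ch}L_{\mathfrak l}(x)/\mathsf K_{\mathfrak l}(x)$, where the right side refers to the critical level of $\mathfrak l$.*

*Proof.* Let $\mathfrak u$ be the sum of the root spaces with $\eta>0$. Let $\mathsf H^\bullet$ be the semi-infinite cohomology of $\mathfrak u[t^{\pm1}]$, with the ghost vacuum adapted to $\hat{\mathfrak n}$. It carries an action of $\hat{\mathfrak l}$. The ghosts add $\operatorname{str}_{\mathfrak u}(\operatorname{ad}a\operatorname{ad}b)$ to the cocycle, so this action is at the critical level. After a twist by a character of $\mathfrak l$, they change the highest weight by $\rho-\rho_{\mathfrak l}$.

Put $s=\zeta^{-2}$ and work over $\mathbb C((\zeta))$. Multiply the root vectors outside $\hat{\mathfrak l}$ by $\zeta$, and subtract $s\eta$ from the Cartan operators. These operators generate a $\mathbb C[[\zeta]]$-lattice in the Verma module $M$. They preserve the dual lattice in $M^\vee$ and the induced lattices in all subquotients.

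Modulo $\zeta$ the rescaled root vectors generate a Weyl–Clifford algebra normalized by $\hat{\mathfrak l}$. The reduction of each lattice is therefore $\mathrm{Fock}\otimes N$, where $N$ is an $\hat{\mathfrak l}$-module. The differential, multiplied by $\zeta$, reduces to the Koszul differential, whose cohomology is $N$ in degree zero. All weight spaces of the complex have finite rank. Hence $\mathsf H^i=0$ for $i\ne0$, the functor $\mathsf H^0$ is exact on these modules, and $\mathsf H^0$ is a flat deformation of $N$.

For $M$, the module $N$ is generated by its top vector. For $M^\vee$, it has no other singular vectors. Both properties pass to the deformation. So the image of $\mathsf H^0(M)\to\mathsf H^0(M^\vee)$ is simple. By exactness this image is $\mathsf H^0(L)$, and $\operatorname{ch}L=\operatorname{ch}\mathrm{Fock}\cdot\operatorname{ch}\mathsf H^0(L)$ up to the shift of weight. ∎

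**4.2.** Let $N,N'$ be highest weight modules with Jantzen filtrations. Let $\operatorname{Jan},\operatorname{Jan}'$ be the sums of the characters of their positive terms, and let $L'$ be the simple quotient of $N'$. Suppose that
$$\operatorname{Jan}+\operatorname{Jan}'=\operatorname{ch}N'.$$
Then $\operatorname{Jan}\le\operatorname{ch}L'$, and $\operatorname{Jan}$ contains the highest weight of $L'$. Hence the maximal submodule of $N$ is $L'$.

**4.3. Proposition.** *Let $\eta\in\mathfrak a$ be integral.*

1. *If $\eta$ lies in a chamber, then $L^\eta(x)=\mathsf K(x)$.*
2. *Suppose the roots vanishing on $\eta$ are $\pm\beta_1,\dots,\pm\beta_d$, where the $\beta_i\in\Delta^+$ are isotropic, mutually orthogonal and orthogonal to $x$. Then $\mathsf K(x)=L^\eta(x)\prod_i\theta(e^{-\beta_i})$.*
3. *If $\eta$ lies in a facet $F$, then $\mathsf K(x)=\sum_y(B_F^\pm)_{xy}(1)L^\eta(y)$.*

*Proof.* Part 1, and part 3 for one-point strings, follow from the theorem of [G].

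In part 2 the loop algebra of $[\mathfrak l,\mathfrak l]$ acts by zero on $L_{\mathfrak l}(x)$. The critical form on $\mathfrak h$ is $\sum\beta_i\otimes\beta_i$, which has rank $d$. So $L_{\mathfrak l}(x)$ is a Fock space of $d$ bosons, and Lemma 4.1 gives the formula. The case $d=1$ gives part 3 for lines.

For pairs, Lemma 4.1 reduces us to $\mathfrak{sl}_2$, treated in [AF], and to $\mathfrak{osp}(1|2)$. The following argument covers both. Let $k=\langle x,\alpha^\vee\rangle$ and the shifted level $\kappa$ be variables, and let $S_i=\kappa L_i$ be the Sugawara operators.

Order monomials by degree, then by the number of even factors. Break ties in favour of the smaller sum of squares of the principal degrees of the even factors. The symbols of $S_{-2i}$ and $S_{1-2i}$ then have leading monomials $h(-i)^2$ and $e(-i)f(1-i)$, which are pairwise coprime. So the Verma module has a $\mathbb C[k,\kappa]$-basis $uS_{-\pi}1$. Here $\pi$ is a partition and $u$ is a PBW monomial divisible by none of these leading monomials. At $\kappa=0$, the quotient by the images of all $S_{-i}$ is thus a flat family $N(x)$ of character $\mathsf K(x)$.

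For $i>0$ the operator $L_i$ is regular at $\kappa=0$. There we have
$$[L_i,S_{-j}]=(i+j)S_{i-j}\quad(i\ne j),\qquad [L_i,S_{-i}]=c\,i(k^2-i^2),$$
with $c\ne0$. Divide the row of $uS_{-\pi}1$ in the Shapovalov matrix by $\kappa^{l(\pi)}$ and set $\kappa=0$. The result is block triangular. Its diagonal block for $\pi$ is the Shapovalov matrix of $N(x)$ times a non-zero multiple of $\prod_i(k^2-\pi_i^2)$.

Compare with the determinant formula recalled in [G]. Writing $a=a_0(1)$ and $w=q^b$, we obtain the Jantzen sums for the family $N$:
$$\operatorname{Jan}(x^0)=\frac{a\mathsf K(x^1)-w\mathsf K(x^0)}{1-w},\qquad
\operatorname{Jan}(x^1)=\frac{a^{-1}w\mathsf K(x^0)-w\mathsf K(x^1)}{1-w}.$$
Thus $\operatorname{Jan}(x^0)+a\operatorname{Jan}(x^1)=a\mathsf K(x^1)$ and $\operatorname{Jan}(x^1)+a^{-1}w\operatorname{Jan}(x^0)=a^{-1}w\mathsf K(x^0)$. Now apply 4.2. ∎

## 5. Real walls

**5.1. Proposition.** *The matrix $P^\xi$ is constant on each alcove of $\mathfrak a_1$. If $\xi$ is generic on a wall, then $P^{\xi\circ-}=\Theta_\xi P^{\xi\circ+}$.*

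*Proof.* We work in bounded height and replace $\xi$ by an integral form with the same signs. In an alcove the deformed Verma module is simple, so 3.2 gives the first assertion.

On the wall of $\gamma$, the Jantzen sum formula for Verma modules has the matrix $Z_\gamma(1+Z_\gamma)^{-1}$. By 4.2 their decomposition matrix is $1+Z_\gamma$. Now (B), (C) and (D) give
$$P^{\xi\circ\pm}=(1+v^{\pm1}Z)P^\xi,$$
where $Z$ is obtained from $Z_\gamma$ by replacing each non-zero coefficient by a power of $v$. Let $Z_{x,\nu}=v^e$ and $y=x-\nu$. It remains to prove
$$e=n_\xi(x)-n_\xi(y).\tag{3}$$

**5.1.1.** Put $R=P^-(P^+)^{-1}$ and $v=\exp\hbar$. Since $\overline R=R^{-1}$, we have $\log R=-2\hbar\,\mathsf r+O(\hbar^3)$ for some matrix $\mathsf r$.

For any real form $\xi$, apply (B) along the line $\xi+t\operatorname{ht}$. This gives $R=R_>R_0R_<$, where $R_0=P^{\xi\circ-}(P^{\xi\circ+})^{-1}$. The non-zero degrees of the three factors satisfy $\xi>0$, $\xi=0$ and $\xi<0$, respectively. Each factor equals $1$ at $v=1$.

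Take $\xi$ generic subject to vanishing on a given degree, and compare first order terms. Together with (E), this shows that
$$\mathsf r=\sum_\gamma Z_\gamma(1+Z_\gamma)^{-1}+(\text{a scalar series in }q).$$
For our original $\xi$ we have $(\log R_0)_{x,\nu}=(v^{-1}-v)v^e$. The second order term of the Campbell–Hausdorff formula then gives
$$e=\sum_\mu\operatorname{sgn}\xi(\mu)\ \mathsf r_{x,\mu}\,\mathsf r_{x-\mu,\nu-\mu}.\tag{4}$$
Both (4) and the right side of (3) are sums over the planes $\Pi\ni\gamma$. We compare them plane by plane.

**5.1.2.** Let $\delta\in\Pi$. The contribution to the right side of (3) is zero. In (4) the terms $\mu$ and $\nu-\mu$ cancel. Indeed, for isotropic $\gamma$ the relevant coefficients of $\mathsf r$ are invariant under translation by $\gamma$. For non-isotropic $\gamma$, one of the two steps must be a multiple of $\delta$, and $\mathsf r$ is scalar in those degrees.

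**5.1.3.** Let $\delta\notin\Pi$, so that $\Pi$ contains finitely many roots. For each pair of roots $\pm\beta\in\Pi$ define a symmetric matrix on $x+(\hat Q\cap\Pi)$. Its entry at $(z,z-k\beta)$ is $(-1)^{p(\beta)}$ if $k\in\mathbb Z$ and $2(z,\beta)=k(\beta,\beta)$, and its other entries vanish.

Let $\Omega$ be the sum of these matrices. For a line $l$, let $\Omega_l$ be the sum of those with $\beta\in l$, and let $d_l(z)$ be its diagonal entries. For $\mu>0$ we have $\Omega_{z,z-\mu}=(-1)^{p(\mu)}\mathsf r_{z,\mu}$.

We claim that $\Omega_l$ commutes with $\Omega-\Omega_l$. Let $\beta$ be a root in $l$.

- If $\beta$ is non-isotropic, $\Omega_l$ is $0$ or $\pm s_\beta$, and (R1) applies.
- If $(\beta,\Pi)=0$, all the matrices are invariant under translation by $\beta$ and preserve $(z,\beta)$.
- Otherwise use the pairs $\{\beta',\beta'+\beta\}$ of (R2). For $(z,\beta)=0$, the step from $z$ by $k\beta'$ occurs exactly when the step from $z+k\beta$ by $k(\beta'+\beta)$ occurs. These steps have the same end and opposite signs. So $\Omega_l(\Omega-\Omega_l)=0$, and the opposite product vanishes by symmetry.

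Using $\Omega$, the contributions of $\Pi$ to (4) and to the right side of (3) make sense for any choice of positive half-plane containing $\gamma$. Both vanish if $\xi\ge0$ on all its roots. Rotate such a half-plane to the given one. When its boundary passes a line $l$, the contribution to the right side of (3) increases by $d_l(x)-d_l(y)$. The contribution to (4) increases by
$$d_l(x)-d_l(y)-[\Omega_l,\Omega-\Omega_l]_{xy}/\Omega_{xy},$$
which is the same number. This proves (3). ∎

## 6. Proof of Theorem 1.2.1

By 3.2 and 4.3, $P^\eta$ is constant on each chamber $C$ and on each facet $F$ of $\mathfrak a$. Denote its values by $P^C$ and $P^F$. Write
$$P^{C\circ+}=H^CP^C,\qquad P^{F^\pm}=A^\pm P^F.$$
At $v=1$ the matrix $H^C$ is the scalar $(q;q)^{-\dim\mathfrak h}$, and $A^\pm$ equals $B_F^\pm$. By (B), $H^C$ is diagonal, and each entry of $A^\pm$ is a power of $v$ times the corresponding entry of $B_F^\pm$.

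### 6.1. Crossing a facet

In bounded height we can pass from $P^{F^+\circ+}$ to $P^{F^-\circ+}$ through alcoves lying far away in the direction $F$. Only the walls parallel to $F$ contribute.

For $\xi$ in this region, a root $\beta$ occurring in $\rho_F(x)$ contributes $(-1)^{p(\beta)}\lfloor\xi(\beta)\rfloor$ to $n_\xi(x)$, and a further $(-1)^{p(\beta)}$ if $\beta\in-\Delta^+$. By (R1) and (R2), on any wall joining $x^k$ and $x^{k+1}$ we get
$$n_\xi(x^k)-n_\xi(x^{k+1})=n_F(x^k)-n_F(x^{k+1})-j_k\xi(\alpha).$$
Put $w_k=u_{k+1}/u_k$. On a string, let $Z_i$ have the entries $a_kw_k^i$ at $(k,k+1)$, and let $Z_i'$ have the entries $a_k^{-1}w_k^i$ at $(k+1,k)$. Proposition 5.1 gives
$$H^{F^-}A^-=G\,H^{F^+}A^+,\qquad G=\cdots\Theta(Z_1)\Theta(Z_0)\,\Theta(Z'_1)^{-1}\Theta(Z'_2)^{-1}\cdots.\tag{5}$$
In the next two lemmas we omit the index $F$, and we conjugate by a diagonal matrix to make all $a_k=1$.

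**6.1.1. Lemma.** *One has $(c^-)^{-1}B^-=G(c^+)^{-1}B^+$. This holds for any interval of indices $k$.*

*Proof.* Define $f_{k,j}\in\mathbb Z[v^{\pm1}][[q]]$ by
$$\sum_jf_{k,j}z^j=\sum_{j\in\mathbb Z}v^{|j|}z^j\ \prod_{i>k}\Big(1-vz\frac{u_i}{u_k}\Big)^{-1}\prod_{i<k}\Big(1-\frac vz\frac{u_k}{u_i}\Big)^{-1}.$$
Then
$$u_k^j(f_{k,j}-vf_{k,j-1})=u_{k+1}^j(f_{k+1,j}-vf_{k+1,j+1}),\tag{6}$$
since both sides are the coefficient of $z^j$ in $(1-v^2)\prod_{i>k}(1-vzu_i)^{-1}\prod_{i\le k}(1-v/(zu_i))^{-1}$. If $k$ is the last index, then $f_{k,j}=vf_{k,j-1}$ for $j>0$. If $k$ is the first index, then $f_{k,j}=vf_{k,j+1}$ for $j<0$.

Put $T^{(i)}_{kl}=v^{-|i|}m_{kl}f_{k,k-l+i}$. Since $m_{k+1,l}=w_k^{k+1-l}m_{kl}$, formula (6) and the two boundary relations say that
$$(1+vZ_i)T^{(i+1)}=(1+v^{-1}Z_i)T^{(i)}\quad(i\ge0),$$
$$(1+vZ'_i)T^{(-i)}=(1+v^{-1}Z'_i)T^{(1-i)}\quad(i\ge1).$$
As $j\to\pm\infty$, $v^{-|j|}f_{k,j}$ tends to $1/c^\mp(x^k)$. So $T^{(i)}$ tends to $(c^\mp)^{-1}B^\mp$ as $i\to\pm\infty$. ∎

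**6.1.2. Lemma.** *One has $A^\pm=B^\pm$, and the family $H^C$ satisfies (1).*

*Proof.* We use induction on the power of $q$. Suppose that, after division of $H^{F^\pm}$ by a common scalar series, $H^{F^\pm}c^\pm\equiv1$ and $A^\pm\equiv B^\pm$ modulo $q^i$. Let $D^\pm$ and $E^\pm$ be the coefficients of $q^i$ in the respective differences. For $i=0$ we have $D^\pm=0$. By (5) and 6.1.1,
$$D^-(1+v^{-1}Z_0)+E^-=\Theta(Z_0)\big(D^+(1+vZ_0)+E^+\big).$$
The matrices $E^\pm$ have finitely many non-zero diagonals and vanish on the main one.

If $E^-_{kl}=E^+_{kl}$, both vanish. Otherwise $A^-_{kl}-A^+_{kl}=B^-_{kl}-B^+_{kl}$, and a difference of two distinct monomials determines each of them.

Starting from the lowest diagonal, we conclude that $E^\pm$ vanish below the main diagonal, and then that $D^-=D^+=:D$. For $i>0$ the matrices $E^\pm$ vanish at $(k,k+1)$, and this entry of the equation reads $(v^{-1}-v)(D_k-D_{k+1})=0$. So $D$ is a scalar and can be absorbed in the common factor. The equation becomes $E^-=\Theta(Z_0)E^+$, and the argument with the lowest diagonal gives $E^\pm=0$. ∎

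### 6.2. Normalization

**Lemma.** *The family $H^C$ satisfies (2).*

*Proof.* Retain the notation of 2.4. We work in bounded height, with $t\gg0$, and in the rows $y\in x+t\omega+\sum\mathbb Z\beta_i$ at bounded distance from $x+t\omega$. All these $y$ are orthogonal to the same roots. So $w_k=q$ and $a_k=1$ along the $\beta_i$-strings.

By (1), $H^C(y)$ is the same for all these $y$. Hence the limit in (2) exists. Write it as $g\,(q;q)^{-d}$. Let $z_i$ be the shift matrix $y\mapsto y-\beta_i$. For the facets through $\eta$ we have $B^\pm=\theta(v^{\pm1}z_i)$.

The chambers around $\eta$ are indexed by $\epsilon\in\{\pm1\}^d$. By 6.1.2,
$$P^{C_\epsilon}(P^\eta)^{-1}=\prod_i\theta(v^{\epsilon_i}z_i)\cdot E$$
with $E$ independent of $\epsilon$. Suppose that $E-1$ has a non-zero coefficient, and take one of least height. By (B) and 4.3(2), it equals $v^{a(\epsilon)}-v^{\sum\epsilon_ij_i}$ for some fixed $(j_i)\ne0$ and all $\epsilon$. This is impossible, since the second monomial varies with $\epsilon$. Hence $E=1$.

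Proposition 5.1 gives
$$P^{C\circ+}=\prod_i\frac{(-v^{-1}q/z_i;q)}{(-vq/z_i;q)}\ P^{\eta\circ+}.$$
Therefore
$$P^{\eta\circ+}(P^\eta)^{-1}=g\prod_i(-vz_i;q)(-vq/z_i;q).\tag{7}$$

The ray from $\xi_0$ in the direction $\eta$ crosses only walls with $\eta(\gamma)<0$. By the choice of $\beta_i,\omega,\eta$, the row $x+t\omega$ of each such $Z_\gamma$ vanishes in bounded height. So $P^{\eta\circ+}$ and $P^+$ agree in this row. By (B), the row of (7) is bounded coefficientwise by that of $P^+\in\mathcal G_+$. The diagonal entry now gives $g\in1+v\mathbb Z[v][[q]]$. ∎

### 6.3. End of the proof

Put $W=P^{C_0}$. By (A) and 6.1.2, $\overline W=P^{-C_0}=\mathsf RW$. By 5.1, $JP^+=H^{C_0}W$. Both $H$ and $h$ satisfy (1) and (2), so on each class they differ by a scalar in $1+v\mathbb Z[v][[q]]$. Hence $J^{-1}hW\in\mathcal G_+$. Positivity and the character formula follow from (B), (C) and 4.3(1).

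If $W'$ is another solution, then $W^{-1}W'$ is bar-invariant and lies in $\mathcal G_+$. So it equals $1$. ∎

## 7. Proof of Theorem 1.1.1

Retain the notation of 1.1. Sections 7.1 and 7.2 are combinatorial and include the case $m=n$.

### 7.1. A formula for $h$

A chamber $C$ orders the indices: $i$ precedes $j$ if $\varepsilon_i-\varepsilon_j>0$ on $C$. For $a>b$, form a path starting at $0$ by running through the indices in this order. Step up at $j\in S_a(x)\setminus S_b(x)$ and down at $j\in S_b(x)\setminus S_a(x)$. The path ends at $e=\tau_a-\tau_b$. Let $n_k$ be the smaller of the numbers of its upward and downward crossings of $[k-1,k]$. Set
$$h^C(x)=\prod_{a>b}\prod_k\big(1-q^{a-b}v^{2k-e}\big)^{-n_k}.\tag{8}$$

**Lemma.** *The family (8) satisfies (1) and (2). At $v=1$ it is the inverse of the denominator in Theorem 1.1.1.*

*Proof.* To check (1) we may count all upward crossings instead of $n_k$, since this changes (8) by a factor depending only on $\tau$. Let $F$ interchange the adjacent indices $i<j$. For $a>b$, let $e'$ and $e''$ be the displacements of the path before and after these two indices, and put $w_{ab}=q^{a-b}v^{e'-e''}$.

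The pairs $a>b$ for which the path of $x^k$ makes opposite steps at $i$ and $j$ correspond to the other points $x^l$ of the string, obtained by reversing both steps. The step at $i$ is upward exactly when $l>k$. The definition of $\rho_F$ gives $w_{ab}=u_l/u_k$ for $l>k$ and $w_{ab}=u_k/u_l$ for $l<k$.

An up-down pair of steps contributes $(1-v^2w_{ab})^{-1}$, and a down-up pair contributes $(1-w_{ab})^{-1}$. These factors make up $1/c_F^\pm(x^k)$. The other factors depend only on the remaining coordinates and on the total displacement at $i,j$. Both are constant along the string. This proves (1).

In the situation of (2), the two indices of each $\beta_i$ are adjacent, and their common coordinate moves away from all others. Each $\beta_i$ contributes $(q;q)^{-1}(v^2q;q)^{-1}$ to the limit. On the remaining indices, every path makes all its upward steps first. So $n_k>0$ implies $2k-e>0$, and (2) follows.

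Finally, write the number of coordinates equal to $a$ as $|\tau_a|+2t_a$, so that $\sum t_a=d$. Then $\sum_kn_k=t_a+t_b+\frac12(|\tau_a|+|\tau_b|-|e|)$. This gives the last assertion. ∎

### 7.2. The bar involution

Fix $I$ and let $X_I=\{x\in X_\tau:x_j\in I\text{ for all }j\}$. The vectors $M_x$, $x\in X_I$, form a basis of a weight space of $\mathbb M_I$. Arrange them in a column $M$.

Restrict the matrices $Z_\gamma$ and the strings to $X_I$, and restrict (8) to $a,b\in I$. This defines $J_I,\mathsf R_I,h_I$. Condition (1) and Lemma 6.1.1 remain valid. Put
$$R_I=\overline{J_I^{-1}h_I}\ \,\mathsf R_I\,h_I^{-1}J_I.$$

**Proposition.** *One has $\psi(M)=R_IM$.*

The proof occupies 7.2.1–7.2.3.

**7.2.1.** The affine Weyl group of $\mathfrak{sl}_r$ permutes the standard vectors of $\mathbb M_I$ multiplied by powers of $q$. Here $s_i$ acts on each tensor factor by $E_i+F_i$ if this is non-zero, and trivially otherwise. If $q^kM_x$ is labelled by $x-k\delta$, this action is the usual permutation of the $\varepsilon_j$, with $\varepsilon_{r+1}=\varepsilon_1-\delta$, up to a constant multiple of $\delta$. The signs $\sigma_j$ are permuted as well.

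Let $T_i=T'_{i,-1}$ be G. Lusztig's symmetry. Let $\psi_i$ be the bar involution of the tensor product over the $i$-th quantum $\mathfrak{sl}_2$. By [L, 5.3.4],
$$T_i(s_iM_x)=v^k\psi_i(M_x),$$
where $k$ is the number of factors of $M_x$ containing $i$ but not $i+1$. Up to a constant, $k$ equals $-\sigma_i\sigma_{i+1}$ if $x_i=x_{i+1}$, and $0$ otherwise.

The factors on which this $\mathfrak{sl}_2$ acts non-trivially are two-dimensional. All but at most one of them carry the same basis vector. In such a weight space the canonical basis is $(1+vZ_{\alpha_i})^{-1}M$, as one sees by applying $E_i$ or $F_i$ to a product of equal vectors. Hence $\psi_i(M)=\Theta(Z_{\alpha_i})M$.

For $\xi$ in the alcove of $w\xi_0$ put $M_x^\xi=v^{n_\xi(x)}T_w(w^{-1}M_x)$, rescaled by a power of $v$ independent of $x$ so that its leading term is $M_x$. The preceding formulas give $M^{\xi\circ-}=\Theta_\xi M^{\xi\circ+}$ at every wall.

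Let $h_I^CV^C$ be the limit of $M^\xi$ as $\xi$ goes deep into the chamber $C$. The computation of 6.1, Lemma 6.1.1 and (1) give
$$M=J_I^{-1}h_IV^{C_0},\qquad V^{F^-}=B_F^-(B_F^+)^{-1}V^{F^+}.\tag{9}$$

**7.2.2.** Let $w$ be the translation by a sufficiently general lattice point $\eta\in C$. Since $T_{w^k}=T_w^k$, each $V_x^C$ is an eigenvector of $T_w$. The eigenvalues are monomials. Their $q$-degrees for $x$ and $y$ differ by $\pm\eta(x-y)$, so they are distinct.

On a weight space, $\psi T_{w^{-1}}\psi$ equals $T_w^{-1}$ up to a signed power of $v$, by [L, 5.2.3]. Comparing the $q$-degrees of the eigenvalues, we get $\psi(V^{-C})=g^CV^C$ with $g^C$ diagonal.

We have $\rho_{-F}=-\rho_F$, and $n_F+n_{-F}$ is constant on strings by (R1) and (R2). So $\overline{B^\mp_{-F}}=B_F^\pm$. Applying $\psi$ to (9) gives
$$g^{F^-}B_F^-(B_F^+)^{-1}=B_F^-(B_F^+)^{-1}g^{F^+}.$$
The entries $(k,k)$ and $(k,k+1)$ of $B_F^-(B_F^+)^{-1}$ are non-zero, and the strings connect $X_I$. Hence all $g^C$ equal one scalar $g$, and $\psi(M)=gR_IM$. Both $R_I$ and the matrix of $\psi$ are unitriangular, so $g$ has constant term $1$. It suffices to show that their determinants agree.

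**7.2.3.** The matrices $B_F^+$ and $B_F^-$ are conjugate, so $\det R_I=\det\overline{h_I}/\det h_I$. The matrix of $\psi$ is a product, over the pairs $a>b$, of diagonal conjugates of the matrices for $\Lambda_a\otimes\Lambda_b$. We may therefore fix $a>b$ and the vectors in all other factors. The corresponding $x$ give all paths with a fixed number of steps and displacement $e$. Let $N(t)$ be the number of paths with this number of steps and displacement $t$. Put
$$\phi_t=\frac{1-q^{a-b}v^t}{1-q^{a-b}v^{-t}}\qquad(t\equiv e\bmod2).$$

Over quantum $\mathfrak{sl}_r$, the module $\Lambda_a\otimes\Lambda_b$ is a multiplicity-free sum of modules whose diagrams have two columns, with lengths differing by $t'\ge|e|$. By the spectral decomposition of the normalized $R$-matrix [DO], on this summand $\psi$ equals its value at $q=0$ times $\prod_{|e|<t\le t'}\phi_t$. The summands with $t'\ge t$ have total dimension $N(t)$ in our weight space. So the contribution to $\det\psi$ is $\prod_{t>|e|}\phi_t^{N(t)}$.

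Let $\Sigma_t$ be the sum of $n_k$ over all paths, where $t=2k-e$. By repeated reflection, the number of paths with $n_k\ge i\ge1$ is $N(t+2i-2)$ if $t>|e|$, and $N(|e|+2i)$ if $0<t\le|e|$. Reversing the order of the steps gives $\Sigma_{-t}=\Sigma_{t+2}$.

For $t>0$, the exponent of $\phi_t$ in $\det R_I$ is thus $\Sigma_t-\Sigma_{t+2}$. This is $N(t)$ for $t>|e|$ and zero otherwise. Hence $g=1$. ∎

### 7.3. End of the proof

The matrix $\ell^I$ is the unique element of $\mathcal G_+$ with $\overline{\ell^I}R_I=\ell^I$. Each coefficient of $R_I$ stabilizes as $I$ grows. By induction on height, so does each coefficient of $\ell^I$.

Let $m\ne n$. The central currents of $\mathfrak{gl}(m|n)$ do not affect the characters, so Theorem 1.2.1 applies. The matrix $(J^{-1}hW)^{-1}\in\mathcal G_+$ satisfies the limiting equation, so it equals $\ell$. Since $J(1)=1$, we get $W(1)^{-1}=\ell(1)h(1)$. By 7.1 this is the required formula.

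For non-integral $x$, the roots joining different classes modulo $\mathbb Z$ contribute nothing to $J$, $\mathsf R$ or $h$. These matrices are then tensor products over the classes, and so is $W$.

For $m=n$, add one generic coordinate and apply Lemma 4.1 to $\mathfrak{gl}(n|n)\subset\mathfrak{sl}(n+1|n)$. ∎

## 8. Proof of 3.1, (A)–(E)

### 8.1. Sheaves on configuration spaces

Write $\nu\in\hat Q^+$ as a sum $\gamma_1+\dots+\gamma_N$ of simple roots. Let $\Sigma$ be the group of permutations preserving this list. Put
$$j:Y_\nu=(\mathbb C^*)^N/\Sigma\hookrightarrow\mathbb A_\nu=\mathbb C^N/\Sigma.$$
We pass from equivariant sheaves to the quotient by taking invariants of the direct image.

Let $\lambda$ be a highest weight. Let $\Gamma\subset\mathbb C$ be the group generated by the numbers $(\lambda,\alpha_i)$ and $\frac12(\alpha_i,\alpha_k)$, where the $\alpha_i$ are the simple roots. A point $\chi$ of the torus $\operatorname{Hom}(\Gamma,\mathbb C^*)$ defines a rank one local system off the diagonals of $Y_\nu$. Its monodromies are:

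- $\chi(-(\lambda,\gamma_a))$ around $t_a=0$;
- $\chi((\gamma_a,\gamma_b))$ around $t_a=t_b$, if $\gamma_a\ne\gamma_b$;
- $-(-1)^{p(\gamma_a)}\chi(\frac12(\gamma_a,\gamma_a))$ for a half-turn of $t_a,t_b$, if $\gamma_a=\gamma_b$.

Let $\mathcal I$ be its intersection complex on $Y_\nu$. We write $\mathcal I_{x,\nu}$ when $\lambda$ is the highest weight of $L(x)$.

**8.1.1. Lemma.** *For $\chi$ in a dense open subset, the Euler characteristic of $(j_{!*}\mathcal I)_0$ is the coefficient of $e^{\lambda-\nu}$ in the simple character of highest weight $\lambda$ divided by $\operatorname{ch}\mathcal U(\hat{\mathfrak n}_-)$.*

*Proof.* Stalk dimensions are constructible in $\chi$. The characters $\exp(2\pi i\epsilon\,\cdot)$ with $\epsilon\neq0$ small are Zariski dense, so it suffices to consider these. We use two results.

- For a central arrangement with exponents close to zero, intersection cohomology is computed, equivariantly, by the image of the Shapovalov map from the flag complex to the Aomoto complex [KV, §§5, 6].
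- For our arrangement, take the contragredient Lie algebra with distinct generators $f_1,\dots,f_N$ and Gram matrix $(\gamma_a,\gamma_b)$. The term of degree $N-k$ of that image is the multilinear part of $\Lambda^k\mathfrak n_-\otimes L$, with the action of $\Sigma$ twisted by the sign [SV, §§5, 6].

To pass to $\hat{\mathfrak g}$, substitute $f_{\alpha_i}\mapsto\sum_{\gamma_a=\alpha_i}\vartheta_af_a$, where the $\vartheta_a$ supercommute and have parity $p(\gamma_a)$. For the free algebras and their Verma modules, this identifies the part of degree $\nu$ with an isotypic component of the multilinear part. It is the component selected by our half-turn signs.

The operator $e_a$ corresponds to $e_{\gamma_a}$ up to sign. The kernels of the contravariant forms are detected by monomials in these operators, so they correspond too. Our component is therefore $(\Lambda^k\hat{\mathfrak n}_-\otimes L)_{\lambda-\nu}$. Take the alternating sum. ∎

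From now on $\chi$ has finite order and lies in a sufficiently small dense open subset; see 8.7. We use mixed Hodge modules [Sa] with coefficients in a cyclotomic field. Then $\mathcal I$ is pure of weight $N$. A complex $V$ of mixed Hodge structures attached to $\nu$ has the *weight polynomial*
$$\sum_{i,k}(-1)^i\dim\operatorname{gr}^W_kH^iV\cdot v^{N-k}.$$

### 8.2. Definition of $P^\xi$ and proof of (A)

For a complex on $Z\times\mathbb C^*$, let $\Phi$ denote extension by $!$ across $0$ and by $*$ across $\infty$, followed by direct image to $Z$. This is both a $*$-image and a $!$-image along an affine line, so it is exact for the perverse t-structure. It commutes with proper direct images in $Z$. When $Z$ is a point, it kills local systems.

For integral $\xi$ put $f^\xi=\prod t_a^{\xi(\gamma_a)}$, and let $\iota:Y_\nu\to\mathbb A_\nu\times\mathbb C^*$ be its graph. Set
$$\mathcal P^\xi_{x,\nu}=\Phi\iota_{!*}\mathcal I_{x,\nu}=\operatorname{Im}(\Phi\iota_!\mathcal I_{x,\nu}\to\Phi\iota_*\mathcal I_{x,\nu}).$$
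Let $P^\xi_{x,\nu}$ be the weight polynomial of its composition factors supported at $0$.

Let $Z\to\mathbb C^N$ be the toric blow-up of all coordinate subspaces, in order of increasing dimension. Its boundary divisors $D_S$ correspond to the non-empty subsets $S\subset\{1,\dots,N\}$. Put $\mu=\sum_{a\in S}\gamma_a$. Along $D_S$ the function $f^\xi$ has order $\xi(\mu)$, and the monodromy is $\chi(\frac12(\mu,\mu)-(x,\mu))$.

A diagonal $t_a=t_b$ meets a boundary orbit only if $t_a/t_b$ is a character of that orbit. So the hypotheses of Lemma 9.1 hold on $Z$ and on its smooth toric refinements. Thus $\Phi\iota_!\mathcal I$ and $\Phi\iota_*\mathcal I$ are direct images of extensions of $\mathcal I$ to $Z$. These extensions are by $!$ where $\xi(\mu)>0$ and by $*$ where $\xi(\mu)<0$. Where $\xi(\mu)=0$ they are by $!$ and by $*$, respectively.

Consequently $\mathcal P^\xi$ depends only on the signs of the $\xi(\mu)$, and it is defined for all directions. Moreover
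$$\Phi\iota_!\mathcal I=\mathcal P^{\xi\circ+},\quad\Phi\iota_*\mathcal I=\mathcal P^{\xi\circ-},\quad \mathcal P^+=j_!\mathcal I,\quad\mathcal P^0=j_{!*}\mathcal I,\quad\mathcal P^-=j_*\mathcal I.$$
The kernel of $j_!\mathcal I\to j_{!*}\mathcal I$ has weights below $N$, so $P^+\in\mathcal G_+$. Verdier duality replaces $(\xi,\chi,v)$ by $(-\xi,\chi^{-1},v^{-1})$, and $\chi^{-1}$ is Galois conjugate to $\chi$. This proves (A).

### 8.3. Proof of (B)

Choose integral representatives of $\xi,\xi'$. Take the intermediate extension of $\mathcal I_{x,\nu}$ along the graph of $(f^\xi,f^{\xi'})$, and apply $\Phi$ in the second coordinate. This gives a mixed Hodge module $\mathcal K_\nu$ on $\mathbb A_\nu\times\mathbb C^*$.

We have $\Phi\mathcal K_\nu=\mathcal P_{x,\nu}^{\xi\circ\xi'}$. To see this, pass to a $\Sigma$-stable smooth refinement of $Z$ on which $f^\xi$ is a morphism to $\mathbb P^1$. By Lemma 9.1, applying $\Phi$ twice to the $!$- or $*$-extension along the graph gives the same choice of $!$ and $*$ as the function $(f^\xi)^kf^{\xi'}$ with $k\gg0$. Now take images.

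The stratum of $\mathbb A_\nu$ with multiplicity $\mu$ at the origin is $Y_{\nu-\mu}$. The disjoint configurations in $\mathbb A_\mu\times Y_{\nu-\mu}$ form an étale neighbourhood of it. There $\mathcal I_{x,\nu}$ becomes $\mathcal I_{x,\mu}\boxtimes\mathcal I_{x-\mu,\nu-\mu}$, twisted by powers of the units $1-t_a/t_b$, which equal $1$ on the stratum. Hence $\mathcal K_\nu$ becomes $\mathcal K_\mu\boxtimes\mathcal I_{x-\mu,\nu-\mu}$, with the same twist and with the coordinate on $\mathbb C^*$ multiplied by $f^\xi$.

Let $\mathcal N_\mu$ be the part of $\operatorname{gr}^W\mathcal K_\mu$ supported on $0\times\mathbb C^*$. Since $\operatorname{gr}^W\mathcal K_\nu$ is semisimple, it is the sum over $\mu$ of the intermediate extensions of $\mathcal N_\mu\boxtimes\mathcal I_{x-\mu,\nu-\mu}$ along the map $(z,t)\mapsto(t,zf^\xi(t))$.

Apply Lemma 9.1 to $\mathbb P^1\times Z$ and the function $zf^\xi$. By the Künneth formula, $\Phi$ takes the summand indexed by $\mu$ to $\Phi(\mathcal N_\mu)\otimes\mathcal P^\xi_{x-\mu,\nu-\mu}$. So in the Grothendieck group
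$$[\mathcal P_{x,\nu}^{\xi\circ\xi'}]=\sum_\mu[\Phi(\mathcal N_\mu)\otimes\mathcal P^\xi_{x-\mu,\nu-\mu}].\tag{10}$$
Each $\Phi(\mathcal N_\mu)$ lies in degree zero, so its weight polynomial has non-negative coefficients. If $\xi(\mu)\ne0$, dilations act transitively on $0\times\mathbb C^*$. Then $\mathcal N_\mu$ is a shifted local system and $\Phi(\mathcal N_\mu)=0$. This proves (B).

### 8.4. Proof of (C)

The $!$- and $*$-extensions across a divisor have the same stalkwise Euler characteristics. So, to compute those of $\Phi\mathcal K$, we may replace $\Phi\mathcal K$ by $\operatorname{pr}_!(\mathcal K\otimes\mathcal L)$ for any Kummer local system $\mathcal L$ on $\mathbb C^*$.

Choose $\mathcal L$ generic. Then, for all subquotients $\mathcal K$ of $\iota_!\mathcal I$ and $\iota_*\mathcal I$, the monodromy on the nearby cycles of $\mathcal K\otimes\mathcal L$ at $0$ and $\infty$ has no eigenvalue $1$. So $\operatorname{pr}_!=\operatorname{pr}_*$ on these objects, and this functor is exact. It takes $\iota_{!*}\mathcal I\otimes\mathcal L$ to $j_{!*}(\mathcal I\otimes(f^\xi)^*\mathcal L)$.

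The last sheaf is the one attached in 8.1.1 to $\lambda+s\xi$. Now take Euler characteristics of the stalks at $0$ in (10) for the pair of directions $(0,\xi)$. This gives (C).

### 8.5. Proof of (D)

The kernel and cokernel of $\mathcal P^{\xi\circ+}_{x,\nu}\to\mathcal P^{\xi\circ-}_{x,\nu}$ account for the two differences in (D). By the hypothesis, the corresponding extensions to $Z$ can differ only along $D_{\{1,\dots,N\}}$. If the monodromy there is non-trivial, both differences vanish.

Otherwise the cone $\mathcal C$ of this map is supported at $0$. By the local product structure, it fits into a triangle $V\to\mathcal C\to V(-1)[-1]$. Since $\mathcal C$ has cohomology only in degrees $-1$ and $0$, the lowest and highest cohomology of $V$ both lie in degree $-1$. So the kernel is $H^{-1}V$ and the cokernel is $H^{-1}V(-1)$. This proves (D).

### 8.6. Proof of (E)

Let $\mathsf S$ be the matrix of weight polynomials of the stalks $(j_{!*}\mathcal I_{x,\nu})_0$. By (10), $P^+\mathsf S=1$. So the coefficients of $P^-(P^+)^{-1}=P^-\mathsf S$ are the weight polynomials of $(j_*\mathcal I)_0=R\Gamma(Y_\nu,\mathcal I)$.

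For $\nu=k\delta$, $k>0$, the local system on $(\mathbb C^*)^N$ has trivial monodromy along dilations. This polynomial is therefore $1-v^{-2}$ times the weight polynomial of the cohomology of a complex on $Y_\nu/\mathbb C^*$. Changing $x$ tensors that complex with a rank one local system, made from the dilation invariant functions $f^\xi$, $\xi(\delta)=0$. This does not change its Euler characteristic, and (E) follows.

### 8.7. The choice of $\chi$

Any finite set of the above assertions holds for all torsion points $\chi$ in a dense open subset. There are countably many assertions. Choose a sequence of torsion points which eventually satisfies each of them.

The polynomial $P^\xi_{x,\nu}$ has non-negative coefficients, its value at $1$ is fixed by (C), and its exponents are bounded in terms of $N$. So it takes finitely many values along the sequence. On a diagonal subsequence all these polynomials stabilize. Their stable values satisfy (A)–(E). ∎

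## 9. A vanishing lemma

Let $Z$ be smooth and let $D\subset Z$ be a simple normal crossings divisor. Let $\mathcal K$ be a mixed Hodge module on $Z\setminus D$, and let $f$ be an invertible function there.

Assume that near each point there are coordinates $(z_1,\dots,z_k,w)$ in which $D=\{z_1\cdots z_k=0\}$ and $f=f_0(w)\prod z_i^{n_i}$. Assume also that in these coordinates the sheaf underlying $\mathcal K$ is an external product of local systems in the variables $z_i$ and a complex in $w$. Then extensions by $!$ or $*$ across different components of $D$ commute. Let $\iota:Z\setminus D\to Z\times\mathbb C^*$ be the graph of $f$.

**9.1. Lemma.** *Both $\Phi\iota_!\mathcal K$ and $\Phi\iota_*\mathcal K$ extend $\mathcal K$ by $!$ across the zeros of $f$ and by $*$ across its poles. Across the other components of $D$ they extend it by $!$ and by $*$, respectively. The natural map between them is the only one extending the identity.*

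*Proof.* The last assertion follows from the others by adjunction. By duality it suffices to treat $\Phi\iota_*\mathcal K$. Away from the zeros of $f$ it is the $*$-extension. So we must show that its stalk vanishes at each point of a component on which $f$ has a zero.

This stalk is the fibre of the restriction map
$$R\Gamma(B^\circ\cap\{|f|>c_1\},\mathcal K)\longrightarrow R\Gamma(B^\circ\cap\{c_1<|f|<c_2\},\mathcal K).$$
Here $0<c_1<c_2$ are small, $B^\circ=B\setminus D$, and we take the limit over polydiscs $B$ around the point.

If no pole passes through the point, both sets are eventually empty. Otherwise project both sets to the coordinates $(\arg z_i,w)$. The fibres are non-empty and convex in the coordinates $\log|z_i|$, and $\mathcal K$ is pulled back from the base. So the restriction map is an isomorphism. ∎
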